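\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\arrow}{\rightarrow}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Common coverings of Ramanujan graphs.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that any finite collection of $(q+1)$-regular Ramanujan graphs has a
common covering which is again Ramanujan. Consequently, in every degree there is
a single tower of Ramanujan graphs whose members cover all the Ramanujan graphs
of that degree.
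\end{abstract}
\maketitle

\section{Introduction}

Fix an integer $q \ge 2$. The eigenvalues $\pm(q+1)$ of a finite connected
$(q+1)$-regular graph are its \emph{trivial} eigenvalues, and the graph is
\emph{Ramanujan} when all the others lie in $[-2\sqrt q,2\sqrt q]$. The first
infinite families came from congruence subgroups of arithmetic lattices
\cite{LPS,Mor}. Bipartite families in every degree were found by Marcus, Spielman
and Srivastava \cite{MSS1,MSS4}, and non-bipartite ones by Huang, McKenzie and
Yau \cite{HMY}. A deterministic construction of the latter is given in \cite{OAI}.

The congruence quotients of a given lattice are more than a sequence of examples.
They form a directed system of coverings, and Glasner \cite{Gla} exploited this
system to build towers of Ramanujan graphs with small girth. Two features are
involved:
\begin{itemize}
\item Every graph in the system has larger Ramanujan coverings. This is now known
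for all bipartite Ramanujan graphs, by \cite{MSS1} and by the work of Hall, Puder
and Sawin \cite{HPS}.
\item Any two graphs in the system have a \emph{common} Ramanujan covering,
because the intersection of two congruence subgroups is a congruence subgroup.
\end{itemize}
The reason for the second feature is lost when the two graphs come from
different quaternion algebras, or are not arithmetic at all. Two regular graphs
of the same degree always have some finite common covering \cite{AG}, and
Leighton \cite{Lei} extended this to any two finite graphs with the same
universal covering tree. These theorems give no control over the spectrum. Their
simplest instance, the fibre product over a common quotient, can destroy the
Ramanujan property. For example, take the graph with two vertices and $q+1 \ge 7$
edges, and two nearly balanced signings of it which differ on one edge. Both
double coverings are Ramanujan, but their fibre product has the eigenvalue
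$q-1>2\sqrt q$.

We show that the second feature is nevertheless a consequence of the Ramanujan
property alone. Let $P_X$ denote the monic polynomial whose roots are the
non-trivial eigenvalues of $X$, with their multiplicities.

\begin{theorem}\label{thm:main}
Any $(q+1)$-regular Ramanujan graphs $X_1,\ldots,X_k$ have a common covering $Z$
which is a Ramanujan graph. It can be chosen so that
$P_{X_1}\cdots P_{X_k}$ divides $P_Z$.
\end{theorem}

As in \cite{Gla}, a \emph{tower} is an infinite sequence of coverings
$\ldots\arrow Z_2\arrow Z_1$.

\begin{theorem}\label{thm:tower}
For every $q\ge 2$ there is a tower of $(q+1)$-regular Ramanujan graphs $Z_n$ with
the following properties:
\begin{enumerate}
\item Every $(q+1)$-regular Ramanujan graph is covered by some $Z_n$.
\item Every non-trivial eigenvalue of every $(q+1)$-regular Ramanujan graph occurs
in $Z_n$ with multiplicity tending to infinity.
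\item The minimal common covering of the $Z_n$ is the $(q+1)$-regular tree.
\end{enumerate}
\end{theorem}

Both theorems come from a statement about arbitrary pairs of regular graphs. For
$x\ge2\sqrt q$ let $r(x)$ be the larger root of $t^2-xt+q$. Put
$r(X)=r(\lambda)$, where $\lambda$ is the maximum of $2\sqrt q$ and the absolute
values of the non-trivial eigenvalues of $X$. Then $\sqrt q\le r(X)<q$, and $X$ is
Ramanujan exactly when $r(X)=\sqrt q$.

\begin{theorem}\label{thm:pair}
Let $X,Y$ be connected bipartite $(q+1)$-regular graphs, and let
$2\sqrt q\le\lambda\le q+1$ satisfy
\begin{equation}\label{eqn:hyp}
r(X)\,r(Y)<q\,r(\lambda).
\end{equation}
For every sufficiently large $M$ there is a connected common covering $Z$, on
$\frac12M(q+1)!\,|VX||VY|$ vertices, such that $P_Z/(P_XP_Y)$ is a polynomial with
all its roots in $(-\lambda,\lambda)$.
\end{theorem}

In particular, if $r(X)r(Y)<q^{3/2}$ then $Z$ has no eigenvalue outside the
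Ramanujan interval other than those it inherits. This holds for every $X$ as soon
as $Y$ is Ramanujan. In section \ref{sec:remarks} we show that such a hypothesis
is needed, and that for certain pairs the bound $q^{3/2}$ is correct up to a
factor of $3$.

We build $Z$ by gluing stars, as in the proofs of Leighton's theorem in
\cite{Woo,She}, and we select the gluing by the interlacing method of
\cite{MSS4}. For random coverings of a single graph, the new part of the expected
characteristic polynomial is an average of matching polynomials \cite{GG,HPS}, so
its roots are controlled by the theorem of Heilmann and Lieb \cite{HL}. This
identity is not available here, because the star gluing is not a random covering
of any fixed graph. Our main step replaces it by a limit. The quotient of the
expected characteristic polynomial by the expected matching polynomial converges
to an explicit determinant, uniformly on the \emph{closed} half-line
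$[2\sqrt q,\infty)$. Uniformity up to the end point is what gives the exact bound
$2\sqrt q$ rather than $2\sqrt q+\epsilon$. The resulting condition
(\ref{eqn:hyp}) is a Kesten--Stigum bound \cite{KS}, of the kind that governs the
non-backtracking spectrum of block models \cite{BLM}.

\medskip
\noindent{\bf Remark:} The graphs $X_i$ in theorem \ref{thm:main} need not be
bipartite, but the covering that we produce is. It is a simple graph if one of
the $X_i$ is. The proof is an existence proof, and we give no explicit bound on
$M$.

\section{Review}

Throughout, $d=q+1$. For $x\ge 2\sqrt q$ we write $u=u(x)=1/r(x)$, so that
\[
x=qu+u^{-1},\qquad 0<u\le q^{-1/2}.
\]

\subsection{Coverings and the Ihara formula}
Graphs may have loops and multiple edges. We write $A_X$ for the adjacency
operator and $\Lk(v)$ for the set of edges leaving a vertex $v$. A covering is a
surjective graph morphism which is bijective on every link. Pulling back
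functions along a covering commutes with the adjacency operators. The bipartite
double covering of a non-bipartite Ramanujan graph is connected and Ramanujan.

Let $X$ be connected, bipartite and $d$-regular, with a \emph{left} and a
\emph{right} side, and let $EX$ be its set of geometric edges. For $e,e'\in EX$
put $K_L^X(e,e')=1$ if $e\ne e'$ and they have the same left end, and
$K^X_L(e,e')=0$ otherwise. Define $K_R^X$ in the same way using right ends. These
are the two blocks of the non-backtracking matrix of $X$. With $C_X=K_L^XK_R^X$,
the Ihara formula \cite{Bass} reads
\begin{equation}\label{eqn:ihara}
\det(I-u^2C_X)=(1-u^2)^{|EX|-|VX|}\det\big((1+qu^2)I-uA_X\big).
\end{equation}
The trivial eigenvalues contribute $(1-u^2)(1-q^2u^2)$ to the last determinant.
It follows that $q^2$ is a simple eigenvalue of $C_X$, and that all its other
eigenvalues have modulus at most $r(X)^2$.

\subsection{The matching polynomial}
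For a finite loopless graph $H$, possibly disconnected, let
\[
\mu_H(x)=\sum_{\text{matchings }m}(-1)^{|m|}x^{|VH|-2|m|},\qquad
\rho(H,v)=\frac{\mu_{H-v}(x)}{\mu_H(x)}.
\]
Say that $v$ has a \emph{full tree of depth $\ell$} if the non-backtracking paths
of length at most $\ell$ from $v$ have distinct end points, and those of lengths
$1,\ldots,\ell-1$ end at vertices of degree $d$. Put $g=u/(1-u^2)$. The next lemma
is the argument of \cite{HL}, with attention to uniformity.

\begin{lemma}\label{lem:HL}
Let $x\ge2\sqrt q$, and let all degrees in $H$ be at most $d$.
\begin{enumerate}
\item $\mu_H(x)>0$ and $0<\rho(H,v)\le g\le\sqrt2$. If $\deg v\le q$ then
$\rho(H,v)\le u$.
\item For an edge $e$ with ends $v,w$,
\[
\mu_H/\mu_{H-e}=1-\rho(H-e,v)\,\rho(H-v,w)\in[\tfrac12,1].
\]
\item There are $\epsilon_\ell\arrow0$, depending only on $q$, with the following
property. If $v$ has a full tree of depth $\ell$, then $\rho(H,v)$ is within
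$\epsilon_\ell$ of $u$ when $\deg v=q$, and within $\epsilon_\ell$ of $g$ when
$\deg v=d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Sorting matchings by the edge which covers $v$ gives
\[
\mu_H/\mu_{H-v}=x-\sum_{\text{edges }vw}\rho(H-v,w).
\]
Each $w$ has degree at most $q$ in $H-v$. Since $x-qu=1/u$ and $x-du=1/g$,
statement (1) follows by induction on $|VH|$. Statement (2) follows from
$\mu_H=\mu_{H-e}-\mu_{H-v-w}$ and $u^2\le\frac12$.

For (3) put $u_0=0$ and $u_{j+1}=1/(x-qu_j)$. Induction on $\ell$ in the same
recursion gives
\[
\frac1{x-u_{\ell-1}\deg v}\le\rho(H,v)\le\frac1{x-u\deg v}.
\]
The $u_j$ increase to $u$. All these functions of $x$ are continuous on the
compact interval $[2\sqrt q,\infty]$, so the convergence is uniform by Dini's
theorem.
\end{proof}

\subsection{Interlacing families}
A \emph{random swap} is a random permutation matrix whose only possible values
are the identity and one fixed transposition.

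\begin{theorem}\label{thm:MSS}
\emph{(\cite[Theorems 3.3, 3.4 and Lemma 3.5]{MSS4}).}
Let $A_1,\ldots,A_m$ be real symmetric matrices of the same size. Let
$P_1,\ldots,P_m$ be independent, each a product of independent random swaps, and
put $N=\sum_iP_iA_iP_i^{T}$. Then $\E\det(xI-N)$ is real-rooted, and with positive
probability the largest eigenvalue of $N$ is at most its largest root. A uniformly
random permutation has the law of a product of independent random swaps.
\end{theorem}

\section{Ramanujan Graphs Glued from Stars}\label{sec:stars}

A \emph{star} is a vertex together with $d$ half-edges.

\begin{definition}
A \emph{pattern} is a finite set $\Sigma$ of stars, divided into left and right
stars, together with a colouring of their half-edges. Each colour $e$ must occur
the same number $m_e\ge1$ of times on the left and on the right. An
\emph{$M$-gluing} is a graph obtained from $M$ copies of every star by matching,
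for each $e$, the left half-edges of colour $e$ with the right ones.
\end{definition}

Every gluing is bipartite and $d$-regular. For colours $e,e'$ let $m_eK_L(e,e')$
be the number of ordered pairs of distinct half-edges of one left star of $\Sigma$
whose colours are $e$ and $e'$. Define $K_R$ likewise.

A function on $\Sigma$ may be viewed as a function on the vertices of any gluing.
Call a subspace $W\subset\R^\Sigma$ \emph{inherited} if it satisfies two
conditions. It is preserved by changing signs on the right stars, and the
adjacency operators of all gluings restrict to one and the same operator
$A_W:W\arrow W$. For such $W$ define the rational function
\begin{equation}\label{eqn:Phi}
\Phi(u)=\frac{\det(I-u^2K_LK_R)}{\det\big((1+qu^2)I-uA_W\big)}.
\end{equation}

\begin{theorem}\label{thm:glue}
Let $\lambda\ge2\sqrt q$, and suppose that $\Phi$ has no zero in
$(0,u(\lambda)]$. For all sufficiently large $M$ there is an $M$-gluing whose
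eigenvalues on $W^\perp$ all lie in $(-\lambda,\lambda)$.
\end{theorem}

For the rest of this section $Z$ is a uniformly random $M$-gluing, $A=A_Z$, and
$s_v\in\Sigma$ is the star of which the vertex $v$ is a copy. Implied constants do
not depend on $M$ or on $x\ge2\sqrt q$.

\begin{lemma}\label{lem:select}
Let $D$ be a fixed symmetric matrix indexed by the vertices. Suppose that
$\E\det(xI-A+D)>0$ for all $x\ge\lambda$. Then for some gluing every eigenvalue of
$A-D$ is less than $\lambda$.
\end{lemma}

\begin{proof}
Let $U$ be $d^{-1/2}$ times the incidence matrix of vertices and half-edges. Then
$UU^T=I$, and $\Pi=I-U^TU$ is an orthogonal projection. A gluing is an involution
$J$ of the half-edges, and $A=d\,UJU^T$. We may write $J=PJ_0P^T$, where $J_0$ is
fixed and $P$ permutes the left half-edges of each colour uniformly and
independently. So theorem \ref{thm:MSS} applies to
\[
N_t=d\,J-U^TDU-t\,\Pi\qquad(t\ge0),
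\]
the last two terms being conjugated by the identity permutation.

We have $UN_tU^T=A-D$. In block form with respect to $\Pi$ one sees that, as
$t\arrow\infty$,
\[
t^{-\operatorname{rank}\Pi}\det(xI-N_t)\arrow\det(xI-A+D)
\]
uniformly on bounded sets of $x$. Also, the eigenvalues of $N_t$ are bounded from
above independently of $t$ and of the gluing. Hence for large $t$ the polynomial
$\E\det(xI-N_t)$ is positive on $[\lambda,\infty)$. By theorem \ref{thm:MSS} some
gluing has all eigenvalues of $N_t$ less than $\lambda$. The same is then true of
its compression $A-D$.
\end{proof}

A \emph{partial gluing} $C$ is a set of disjoint pairs of half-edges, where the
two members of a pair have the same colour and lie on opposite sides. If $j_e$ of
its pairs have colour $e$, then
\begin{equation}\label{eqn:prob}
\Pr(C\subset Z)=\prod_e\prod_{i=0}^{j_e-1}\frac1{m_eM-i}.
\end{equation}

\begin{lemma}\label{lem:local}
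Let $S$ be a set of boundedly many vertices, and let $C$ be a partial gluing of
half-edges belonging to $S$. As $M\arrow\infty$, uniformly in $x\ge2\sqrt q$,
\[
\frac{\E[\mu_{Z-S}(x)\mid C\subset Z]}{\E\,\mu_Z(x)}=g^{|S|}(1-u^2)^{|C|}+o(1).
\]
\end{lemma}

\begin{proof}
We can force any partial gluing $C'$ into $Z$ one pair at a time. If the pair
$hh'$ is absent, replace the edges $hk'$ and $kh'$ by $hh'$ and $kk'$. The
resulting graph $Z^{C'}$ has the law of $Z$ conditioned on $C'\subset Z$. Each
step deletes two edges and adds two, so lemma \ref{lem:HL}(2) gives
\begin{equation}\label{eqn:switch}
\mu_{Z^{C'}}\le4^{|C'|}\mu_Z.
\end{equation}
The numerator in the lemma is therefore $\E\,\mu_{Z^C-S}$, and by lemma
\ref{lem:HL}(1) the ratio $\mu_{Z^C-S}/\mu_Z$ is bounded.

Fix $\ell\ge3$. Call $Z$ \emph{good} if the non-backtracking paths of length at
most $\ell$ which start in $S$ all have distinct end points. If two of these paths
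have the same end, their union either joins two vertices of $S$ or contains a
circuit. In both cases it is a partial gluing $C'$ with $j\le2\ell$ pairs which
meets at most $j-1$ vertices outside $S$. There are $O_\ell(M^{j-1})$ such $C'$
for each $j$. By (\ref{eqn:prob}) and (\ref{eqn:switch}), each of them satisfies
$\E[\mu_Z1_{C'\subset Z}]=O_\ell(M^{-j})\,\E\,\mu_Z$. Hence
\begin{equation}\label{eqn:bad}
\E[\mu_Z1_{Z\text{ is not good}}]=O_\ell(M^{-1})\,\E\,\mu_Z.
\end{equation}

Suppose that $Z$ is good. Then $Z^C-S$ arises from $Z$ by deleting the vertices of
$S$ and then adding $|C|$ edges, whose ends are distinct former neighbours of $S$.
Perform these operations one at a time. A vertex about to be deleted has degree
$d$ and a full tree of depth $\ell$, so its deletion multiplies $\mu$ by
$g+O(\epsilon_\ell)$. The ends of an edge about to be added have degree $q$ and
disjoint full trees of depth $\ell-1$, so its addition multiplies $\mu$ by
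$1-u^2+O(\epsilon_{\ell-1})$. Thus
\[
\mu_{Z^C-S}/\mu_Z=g^{|S|}(1-u^2)^{|C|}+O(\epsilon_\ell+\epsilon_{\ell-1}).
\]
Combine this with (\ref{eqn:bad}), and let first $M$ and then $\ell$ tend to
infinity.
\end{proof}

\begin{proposition}\label{prop:limit}
Let $\delta$ be a real matrix indexed by $\Sigma$, and put
$D(v,w)=\delta(s_v,s_w)/M$. As $M\arrow\infty$, the quotient
\[
\frac{\E\det(xI-A+D)}{\E\,\mu_Z(x)}
\]
converges uniformly on $[2\sqrt q,\infty)$ to a bounded continuous function. For
$\delta=0$ the limit is $\det(I-u^2K_LK_R)$.
\end{proposition}

\begin{proof}
A \emph{marked set} is a set $S$ of vertices, each of which is given an
\emph{entrance} and an \emph{exit}. Each of the two is either a half-edge at that
vertex or the symbol $*$, and they may not be the same half-edge. Define a matrix
$N$ indexed by $S$ as follows:
\begin{itemize}
\item $N(v,w)=1$ if the exit of $v$ and the entrance of $w$ are half-edges of the
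same colour on opposite sides;
\item $N(v,w)=-D(v,w)$ if the exit of $v$ and the entrance of $w$ are both $*$;
\item $N(v,w)=0$ otherwise.
\end{itemize}
If a permutation $\pi$ of $S$ has $\prod_vN(v,\pi v)\ne0$, it pairs the exit
half-edges with the entrance half-edges and so defines a partial gluing $C(\pi)$.

Expand $\det(xI-A+D)$ over permutations of the vertices, writing every entry of
$A-D$ as a sum with one term for each edge of $Z$ and one term from $-D$. In a
term of this expansion, the edges traversed in both directions form a matching,
and each of them contributes $-1$. Let $S$ consist of the vertices which are not
covered by this matching and do not contribute a factor $x$. It is marked in the
obvious way, with $*$ recording a factor from $-D$. Summing over the matchings
first, we obtain
\[
\det(xI-A+D)=\sum_{S}(-1)^{|S|}\mu_{Z-S}(x)\sum_\pi\sgn(\pi)\,
1_{C(\pi)\subset Z}\prod_{v\in S}N(v,\pi v),
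\]
where $S$ runs over the marked sets.

The half-edges used by $C(\pi)$ are exactly the marked ones, whatever $\pi$ is.
Hence neither $\Pr(C(\pi)\subset Z)$ nor the conditional law of $Z-S$ depends on
$\pi$. Writing $C$ for any one of the $C(\pi)$, we get
\begin{equation}\label{eqn:expand}
\E\det(xI-A+D)=\sum_S(-1)^{|S|}\det N\cdot\Pr(C\subset Z)\,
\E[\mu_{Z-S}(x)\mid C\subset Z].
\end{equation}

The \emph{class} of a marked vertex is the triple consisting of its star in
$\Sigma$, its entrance and its exit. The classes form a finite set $\mathcal C$
which does not depend on $M$. Two vertices of the same class give equal rows of
$N$. So only marked sets with at most one vertex in each class contribute to
(\ref{eqn:expand}). In particular $|S|$ is bounded, and lemma \ref{lem:local}
applies to every term.

A given set of classes $\mathcal T\subset\mathcal C$ is realized by
$M^{|\mathcal T|}(1+o(1))$ marked sets. Consider a non-zero term of $\det N$ for
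one of them, and distribute the remaining factors of (\ref{eqn:expand}) among its
$|\mathcal T|$ entries. By (\ref{eqn:prob}) and lemma \ref{lem:local}, after
division by $\E\,\mu_Z$ a pair of half-edges of colour $e$ receives the asymptotic
weight
\[
\frac{g(1-u^2)}{m_eM}=\frac u{m_eM},
\]
and a pair of symbols $*$ at stars $s,s'$ receives the weight
$-g\,\delta(s,s')/M$. The powers of $M$ cancel. Let $\mathcal N$ be the matrix
indexed by $\mathcal C$ which is defined like $N$, but with entries $u/m_e$ and
$-g\,\delta(s,s')$ in the first two cases. We conclude that the quotient converges
uniformly to
\[
\sum_{\mathcal T\subset\mathcal C}(-1)^{|\mathcal T|}\det\mathcal N_{\mathcal T}
=\det(I-\mathcal N).
\]
This is a polynomial in $u$ and $g$, so it is bounded and continuous.

If $\delta=0$, the classes involving $*$ have a zero row or a zero column and may
be discarded. Then $\mathcal N=uFG$, where the intermediate index is a pair
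(colour, side). Here $F$ has the entry $1$ at a class and the pair formed by its
exit colour and the opposite side. The matrix $G$ has the entry $1/m_e$ at a pair
$(e,\text{side})$ and a class on that side with entrance colour $e$. All other
entries are zero. Since
\[
GF=\begin{pmatrix}0&K_L\\K_R&0\end{pmatrix},
\]
we have $\det(I-\mathcal N)=\det(I-uGF)=\det(I-u^2K_LK_R)$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:glue}]
Let $\delta$ be the symmetric operator on $\R^\Sigma$ which equals $A_W$ on $W$
and vanishes on its orthogonal complement. The corresponding matrix $D$ agrees
with $A$ on $W$ and vanishes on $W^\perp$. With $w=\dim W$, every gluing satisfies
\[
\det(xI-A+D)=\frac{x^w\det(xI-A)}{\det(xI-A_W)}
=\frac{(1+qu^2)^w\det(xI-A)}{\det\big((1+qu^2)I-uA_W\big)}.
\]
Apply proposition \ref{prop:limit} both to $\delta$ and to $0$. It shows that
$\E\det(xI-A+D)/\E\,\mu_Z$ has a continuous uniform limit on $[2\sqrt q,\infty)$,
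and that this limit equals $(1+qu^2)^w\Phi(u)$ off the spectrum of $A_W$. So
$\Phi$ has no pole in $(0,q^{-1/2}]$, and the equality holds everywhere. Note that
this includes the case in which $2\sqrt q$ is itself an eigenvalue of $A_W$.

As $\Phi(0)=1$, the hypothesis implies that $\Phi$ is bounded below by a positive
constant on $[0,u(\lambda)]$. Therefore, for large $M$, $\E\det(xI-A+D)>0$ for all
$x\ge\lambda$. Lemma \ref{lem:select} gives a gluing whose eigenvalues on
$W^\perp$ are less than $\lambda$. Changing signs on the right side preserves
$W^\perp$ and anticommutes with $A$, so these eigenvalues are symmetric about $0$.
\end{proof}

\section{Explicit patterns}

We now compute $\Phi$ for two patterns. The first one produces common coverings.

\begin{proof}[Proof of theorem \ref{thm:pair}]
The colours are the pairs $(e,f)\in EX\times EY$. There is one star for each
triple $(v,w,\sigma)$, where $v\in VX$ and $w\in VY$ lie on the same side and
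$\sigma:\Lk(v)\arrow\Lk(w)$ is a bijection. The star lies on that side, and its
half-edges have the colours $(e,\sigma e)$, $e\in\Lk(v)$. Every colour occurs $q!$
times on each side, and there are $\frac12d!\,|VX||VY|$ stars. For any gluing, the
first coordinates of stars and colours define a covering map to $X$, and the
second coordinates define one to $Y$.

Prescribing two values of $\sigma$ leaves $(q-1)!$ choices. Therefore
\[
K_L=\frac1q\,K_L^X\otimes K_L^Y,\qquad K_R=\frac1q\,K_R^X\otimes K_R^Y,\qquad
K_LK_R=\frac1{q^2}\,C_X\otimes C_Y.
\]
Let $W$ be the span of the functions pulled back from $X$ and from $Y$. It is
inherited. On each side all the pairs $(v,w)$ occur equally often. So $W$ is the
orthogonal sum of three spaces: the functions constant on each side, the
non-trivial eigenfunctions of $X$, and those of $Y$. Hence
\begin{equation}\label{eqn:old}
\det(xI-A_W)=(x^2-d^2)P_X(x)P_Y(x).
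\end{equation}

The eigenvalues of $K_LK_R$ are the numbers $ab/q^2$, where $a$ and $b$ run over
the eigenvalues of $C_X$ and $C_Y$. The pairs with $a=q^2$ or $b=q^2$ contribute
\[
\det(I-u^2C_X)\det(I-u^2C_Y)/(1-q^2u^2)
\]
to the numerator of (\ref{eqn:Phi}). By (\ref{eqn:ihara}) and (\ref{eqn:old}) this
is the denominator times a power of $1-u^2$. So for some integer $\kappa$
\begin{equation}\label{eqn:product}
\Phi(u)=(1-u^2)^\kappa\prod_{a\ne q^2,\ b\ne q^2}\Big(1-\frac{u^2ab}{q^2}\Big).
\end{equation}
For $0<u\le u(\lambda)$, condition (\ref{eqn:hyp}) gives
\[
\Big|\frac{u^2ab}{q^2}\Big|\le\Big(\frac{r(X)r(Y)}{q\,r(\lambda)}\Big)^2<1.
\]
Thus $\Phi$ has no zero there, and theorem \ref{thm:glue} provides the gluing $Z$.
Since $\lambda\le d$, the eigenvalue $d$ of $Z$ is simple, so $Z$ is connected.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Replace each non-bipartite $X_i$ by its bipartite double covering. Two Ramanujan
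graphs have $r(X)r(Y)=q<q^{3/2}$, so theorem \ref{thm:pair} applies to them with
$\lambda=2\sqrt q$. The resulting common covering is bipartite and Ramanujan, and
we finish by induction on $k$.
\end{proof}

The second pattern lowers the degree without lowering the girth.

\begin{proposition}\label{prop:immerse}
Let $H$ be a bipartite $(Q+1)$-regular Ramanujan graph with $Q>q$. There is a
$(q+1)$-regular Ramanujan graph with a morphism to $H$ which is injective on every
link. Its girth is at least that of $H$.
\end{proposition}

\begin{proof}
The colours are the edges of $H$. Take one star for each vertex $v$ of $H$ and
each $d$-element subset of $\Lk(v)$, coloured by that subset. Every gluing maps to
$H$ as required, and closed non-backtracking paths go to closed non-backtracking
paths. Here $m_e=\binom Qq$, so $K_L=(q/Q)K_L^H$ and $K_R=(q/Q)K_R^H$. Let $W$
consist of the functions constant on each side. Then
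\[
\Phi(u)=(1-u^2)^{-1}\prod_{a\ne Q^2}\big(1-u^2q^2a/Q^2\big),
\]
where $a$ runs over the eigenvalues of $C_H$. In this product $|a|\le Q$, so
$|u^2q^2a/Q^2|\le q/Q<1$ for $u\le q^{-1/2}$. Now apply theorem \ref{thm:glue}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:tower}]
Enumerate the $(q+1)$-regular Ramanujan graphs as $R_1,R_2,\ldots$. Put $Z_1=R_1$,
and let $Z_{n+1}$ be given by theorem \ref{thm:main} for the graphs
$Z_n,R_1,\ldots,R_{n+1}$. Property (1) is clear. Property (2) holds because
$P_{R_i}^{\,n-i}$ divides $P_{Z_n}$ for $n\ge i$.

For a prime $Q>q$ with $Q\equiv1\pmod 4$, there are bipartite $(Q+1)$-regular
Ramanujan graphs of arbitrarily large girth \cite{LPS}. By proposition
\ref{prop:immerse} the girths of the $R_i$ are unbounded. Hence the girth of $Z_n$
tends to infinity, and (3) follows.
\end{proof}

\section{Remarks and open questions}\label{sec:remarks}

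\begin{itemize}
\item The products of eigenvalues in (\ref{eqn:product}) are not an artifact of
the construction. For sufficiently symmetric graphs they can be detected in every
common covering.

\begin{proposition}\label{prop:sharp}
Let $X,Y$ be connected bipartite $d$-regular graphs, each edge-transitive under
its side-preserving automorphisms, with $P_X$ and $P_Y$ coprime. Let $\alpha>0$ be
a root of $P_X$ and $\beta>0$ a root of $P_Y$. For every connected finite common
covering $Z$, the polynomial $P_Z/(P_XP_Y)$ has a root which is at least
$\alpha\beta/d$.
\end{proposition}

\begin{proof}
Pulled back to $Z$, the non-trivial eigenfunctions of $X$ are orthogonal to those
of $Y$, since the eigenvalues differ. These eigenfunctions span the functions with
sum zero on each side. So a uniformly random vertex on one side of $Z$ has
independent images in $X$ and in $Y$.

Let $\{f_i\}$ and $\{g_j\}$ be orthonormal bases for the eigenspaces of $\alpha$
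and $\beta$. By independence, the functions $h_{ij}=f_ig_j$ on $Z$ are orthogonal
to everything pulled back from $X$ or from $Y$. The kernel $\sum_if_i(v)f_i(v')$
is invariant under automorphisms, and each $f_i$ has the same norm on both sides.
So the kernel equals a constant $c$ on the diagonal and $c\alpha/d$ on every edge.
The same holds in $Y$ with $\beta$ in place of $\alpha$. Therefore
\[
\sum_{i,j}\langle A_Zh_{ij},h_{ij}\rangle
=\frac{\alpha\beta}d\sum_{i,j}\|h_{ij}\|^2,
\]
and some $h_{ij}$ has Rayleigh quotient at least $\alpha\beta/d$.
\end{proof}

If such a pair has $r(X)r(Y)\ge3q^{3/2}$, we can take
$\alpha\beta>3q^{3/2}\ge2d\sqrt q$. Every common covering then has a new
eigenvalue above $2\sqrt q$.

Such pairs exist in every degree. For a prime $p>d^2+1$, consider the vectors in
$(\Z/p\Z)^d$ with coordinate sum $0$ or $1$. Join each vector $a$ of the first
kind to the vectors $a+e_i$, where $e_1,\ldots,e_d$ is the standard basis. This
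graph is connected and edge-transitive. With $\omega=e^{2\pi i/p}$, its
non-trivial eigenvalues are $\pm|\omega^{k_1}+\ldots+\omega^{k_d}|$, where the
$k_i$ are not all equal. The largest of them tends to $d$ as $p$ grows. Their
squares are sums of $d^2$ powers of $\omega$, in which some but not all of the
non-trivial powers occur, so they are irrational elements of $\Q(\omega)$. Two
distinct large primes therefore give a pair as required.

\item Interlacing bounds one end of the spectrum only, which is why our coverings
are bipartite. For congruence quotients of one lattice the size of a common
covering is polynomial in the sizes of the two graphs, whereas our argument gives
no such bound. This leaves two questions.

\begin{question}
Do two non-bipartite Ramanujan graphs of the same degree always have a
non-bipartite common Ramanujan covering?
\end{question}

\begin{question}
For fixed $q$, can the common Ramanujan covering of $X$ and $Y$ be chosen with a
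number of vertices polynomial in $|VX||VY|$?
\end{question}
\end{itemize}

\end{document}
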